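\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\ab}{\mathfrak{a}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\allowdisplaybreaks

\begin{document}

\title[Topological recursion and hyperbolic 3-manifolds]{Topological recursion computes the perturbative Chern--Simons invariants of cusped hyperbolic 3-manifolds}
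\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be the perturbative series of complex Chern--Simons theory on a one-cusped hyperbolic 3-manifold, as defined by Dimofte and Garoufalidis. Dijkgraaf, Fuji and Manabe, and then Borot and Eynard, conjectured that this perturbation theory is given by a wave function of Topological Recursion on the curve of the A-polynomial. We prove a corrected form of the conjecture, for every such manifold and to all orders. The wave function is based at half the divisor of the torsion form. It is evaluated on the gluing curve with generic cone angles and framing, and this deformation is then removed. No deformation is needed if the character curve is smooth, simply ramified and transversal at its ideal points. The proof characterises both sides by the regularity of their $x$-$y$ transforms. It also shows that Nahm sums of any rank with generic parameters are computed by Topological Recursion.
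\end{abstract}

\maketitle

\section{Introduction}

Topological Recursion (TR) \cite{EO} produces an infinite family of differentials from a curve and two functions on it. One of its most surprising predictions concerns hyperbolic knots: applied to the curve of the A-polynomial, TR should give complex Chern--Simons perturbation theory to all orders (see \cite[Sec.~7]{Ey}). We prove a version of this statement for every hyperbolic 3-manifold with one cusp. Our tool is the exchange of $x$ and $y$ studied in \cite{Ho,ABDKS}, applied locally and to wave functions.

Our conventions are as follows. Let $\Sigma$ be a compact connected Riemann surface of genus $\gen$ with a symplectic basis of cycles $(\mathcal A,\mathcal B)$. We write $d\ab$ for the vector of normalised holomorphic differentials, $\Pi$ for the period matrix, $B$ for the normalised Bergman kernel and $E$ for the prime form \cite{Fay}. Two meromorphic differentials $dx,dy$ make $\Sigma$ a \emph{spectral curve} if
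\begin{itemize}
\item all zeros of $dx$ are simple, and
\item $dy$ is holomorphic and non-zero at these zeros.
\end{itemize}
Let $R$ be the set of zeros of $dx$, and let $\sigma$ be the local involution preserving $x$ near $a\in R$. Starting from $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=B$, TR defines
\begin{align}\label{TR}
\omega_{g,n+1}(p,I)={}&\sum_{a\in R}\Res_{w\to a}\frac{\frac12\int_{\sigma w}^wB(p,\cdot)}{(y(w)-y(\sigma w))\,dx(w)}\\
&\times\Big(\omega_{g-1,n+2}(w,\sigma w,I)+{\sum}'\omega_{g_1,|I_1|+1}(w,I_1)\,\omega_{g_2,|I_2|+1}(\sigma w,I_2)\Big).\nonumber
\end{align}
The primed sum runs over $g_1+g_2=g$ and $I_1\sqcup I_2=I$ and omits $\omega_{0,1}$. The \emph{stable} forms, those with $n\ge1$ and $2g-2+n>0$, are symmetric and have poles only on $R$. They have no residues and no $\mathcal A$-periods, and they do not change under $y\to y+cx+c'$.

Let $\mathcal D$ be a divisor of degree zero on $\Sigma\setminus R$ with half-integer coefficients. Let $\int_{\mathcal D}$ denote integration over a chain with boundary $\mathcal D$, and put $\ab(\mathcal D)=\int_{\mathcal D}d\ab$. For a characteristic $\kappa=(\kappa',\kappa'')$, the \emph{non-perturbative wave function} of \cite{EM,BE}, without its unstable prefactors, is
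\begin{align}\label{tau}
\mathcal T_\kappa(\mathcal D)=\sum_{u\in\Z^\gen+\kappa'}\exp\bigg(&\pi i\,u^T\Pi u+2\pi i\,u^T(\ab(\mathcal D)+\kappa'')\\
&+\sum_{\rm stable}\frac{\hbar^{2g-2+n}}{n!}\Big(\int_{\mathcal D}+\oint_{u\cdot\mathcal B}\Big)^{\otimes n}\omega_{g,n}\bigg).\nonumber
\end{align}
This is a power series in $\hbar$ with leading term $\theta[\kappa](\ab(\mathcal D))$. We set
\[
\Psi_\kappa(\mathcal D):=\mathcal T_\kappa(\mathcal D)\big/\theta[\kappa](\ab(\mathcal D))=1+O(\hbar).
\]

\subsection{Gluing Curves and the Knot Conjecture}
Let $\cZ=(\C\setminus\{0,1\})^N$ be the space of shapes of $N$ ideal tetrahedra. Put $z_i'=1/(1-z_i)$ and $z_i''=1-1/z_i$, and let $Z_i,Z_i',Z_i''$ be local logarithms with sum $i\pi$.

\begin{definition}\label{def:NZ}
A \emph{Neumann--Zagier datum} consists of vectors $f,f''\in\Z^N$ and complex $N\times N$ matrices $\bA,\bB$ whose first $N-1$ rows are integral, such that $\bB$ is invertible and $Q=\bB^{-1}\bA$ is symmetric. We put
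\[
b=\tfrac12(Qf+f''),\qquad U=QZ+Z'',\qquad X=\bB(U-2\pi i\,b),\qquad Y=-\bB^{-T}Z,
\]
and $x=X_N$, $y=Y_N$. For $t\in(\C^*)^{N-1}$ the \emph{gluing curve} is
\[
C_t=\{z\in\cZ:\ e^{X_j}=t_j\ \text{ for } j<N\}.
\]
\emph{Framing} by $\epsilon\in\C$ changes the last row of $\bA$ so that $dx$ becomes $dx+\epsilon\,dy$. It does not affect $C_t$ or $y$.
\end{definition}

Throughout, $M$ is an oriented hyperbolic 3-manifold of finite volume with one cusp and a chosen meridian. We use \emph{essential} ideal triangulations, which are those in which no edge can be homotoped into the cusp. They exist, and they are exactly the triangulations that carry the complete structure \cite{KSS1}. Such a triangulation gives a datum whose rows describe $N-1$ of the edges and the meridian \cite{NZ,DG}.

In this case $C_\one$, with $\one=(1,\dots,1)$, is Thurston's gluing variety, and $t$ prescribes complex cone angles around the edges. If $m,l$ are the eigenvalues of the meridian and of a suitably oriented longitude, then $e^x=m^2$ and $dy=d\log l+c\,dx$ on $C_\one$. The \emph{geometric component} of $C_\one$ is the one through the complete structure. For a knot it is birational to the curve of the geometric factor of the A-polynomial, in the variables $(m^2,l)$ \cite{Du}.

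Let $\beta_n$ be the Bernoulli numbers with $\beta_1=\frac12$, and let
\[
\varphi(Z)=\exp\sum_{n\ge0}\frac{\beta_n\hbar^{n-1}}{n!}\Li_{2-n}(e^{-Z})
\]
be the quantum dilogarithm. The perturbative Chern--Simons partition function of \cite{Di,DG} is the formal Gaussian expansion, at the critical point $\tilde Z=Z$, of
\begin{equation}\label{SI}
\psi=\int\frac{d^N\tilde Z}{(2\pi\hbar)^{N/2}}\exp\bigg(\frac{\frac12\tilde Z^TQ\tilde Z-\tilde Z^TU}{\hbar}-b^T\tilde Z\bigg)\prod_{i=1}^N\varphi(\tilde Z_i)=e^{S/\hbar}\,\alpha\,\Phi .
\end{equation}
Here $dS=-Z^TdU=Y^TdX$. The one-loop term is given by
\begin{equation}\label{alpha}
\alpha^{-2}=\det\big(\diag(z_i')-Q\big)\,e^{2b^TZ}\prod_iz_i''=\text{const}\cdot e^{f^TU}\tau,
\end{equation}
where
\[
\tau=\delta\prod_i z_i^{f_i''-1}(z_i'')^{-f_i},\qquad \delta=\det\big(\bA\diag(z_i-1)+\bB\big).
\]
The coefficients of $\Phi=1+\sum_{n\ge1}\hbar^n\Phi_n(z)$ are rational functions. Up to a constant, $\tau$ is the torsion of \cite{DG}, and $e^{\hbar f^TQf/8}\Phi$ is their series of higher loop invariants. Its value at the complete structure is a topological invariant, up to a factor $e^{\hbar k/24}$ with $k\in\Z$ \cite{GSW}. The generalised volume conjecture predicts that $\psi$ gives the asymptotics of the coloured Jones polynomial. We do not address that question.

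Dijkgraaf, Fuji and Manabe \cite{DFM} proposed that TR on the geometric component computes Chern--Simons perturbation theory. Borot and Eynard \cite{BE} added the sum over $u$ in \eqref{tau}. In our notation they conjectured that
\begin{equation}\label{BE}
\Phi(p)^2=c(\hbar)\,\Psi_\kappa(p+\iota p-o-\iota o),\qquad \iota:(m,l)\mapsto(1/m,1/l),
\end{equation}
for a suitable base point $o$ and characteristic $\kappa$. They checked the first orders for the figure-eight knot and for the punctured torus bundle $L^2R$. The figure-eight knot is also the subject of recent work of Hock and Shadrin \cite{HS2}.

\subsection{Main Theorem}
The base point and the characteristic are free parameters in \eqref{BE}. We replace them by data determined by the \emph{torsion form} $\Omega=dx/\tau$.

\begin{definition}\label{def:Psi}
Let $\Omega$ be a meromorphic differential on a spectral curve, without zeros or poles in $R$. Choose an effective divisor $G$ of degree $\gen$ on $\Sigma\setminus R$ with $h^0(G)=1$, and put
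\[
D=\tfrac12\dv\Omega-G,\qquad \Psi(p):=\Psi_\kappa(p+D).
\]
Here $\kappa$ is the half-integer characteristic for which $p\mapsto\theta[\kappa](\ab(p+D))$ has the zero divisor $G$.
\end{definition}
\noindent
Such a $\kappa$ exists by Riemann's theorem, because twice the Riemann class is canonical. For a component of $C_t$ we take $\Sigma$ to be its smooth projective model and $\Omega=dx/\tau$.

\begin{theorem}\label{Thm:main}
\emph{(a)} For every Neumann--Zagier datum there is a dense Zariski open set $\mathcal U\subset(\C^*)^{N-1}$ with the following property. For $t\in\mathcal U$ and all but finitely many framings $\epsilon$, each component $\Sigma$ of $C_t$ is a spectral curve, $\Psi$ is defined on it, and to all orders in $\hbar$
\begin{equation}\label{main}
\frac{\Phi(p)}{\Phi(p')}=\frac{\Psi(p)}{\Psi(p')}\qquad\text{for } p,p'\in\Sigma .
\end{equation}

\emph{(b)} Let $M$ be any one-cusped hyperbolic 3-manifold with an essential triangulation. Then $\tau\not\equiv0$ on the geometric component. If $p,p'$ are points of this component with $\tau\neq0$, and $p_t,p_t'\in C_t$ tend to $p,p'$, then
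\[
\frac{\Phi(p)}{\Phi(p')}=\lim_{(t,\epsilon)\to(\one,0)}\frac{\Psi(p_t)}{\Psi(p'_t)} .
\]
The limit is taken coefficientwise, through the pairs $(t,\epsilon)$ allowed in \emph{(a)}.
\end{theorem}

Thus the classical gluing curves and the one-loop term determine all higher loops through \eqref{TR}. The constant that is lost in the ratio is recovered, also from TR, in Corollary \ref{cor:const}. Part (a) uses only the symplectic property of the gluing equations. It therefore covers manifolds with several cusps, where the other meridians are counted among the edges, and the $PGL(n,\C)$ equations of \cite{GZ}.

The limit in (b) cannot always be omitted, see Sec.~\ref{ex:cover}. Our second result gives natural conditions under which it can. A point of $C_\one$ determines, up to conjugation, a representation $\rho:\pi_1M\to PSL_2(\C)$ and a fixed point $\xi\in\PP^1$ of the cusp group. Let $\Delta\subset(\PP^1)^N$ be the zero set of $\delta$, homogenised to degree one in each $z_i$. We call a point $P$ of the projective model $\Sigma$ of the geometric component
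\begin{itemize}
\item \emph{smooth} if $(\rho,\xi)$ extends holomorphically to $P$, the orbit of $\xi$ at $P$ is infinite, and the first-order deformations of $(\rho,\xi)$ at $P$ modulo conjugation form a line;
\item \emph{transversal} if $z(P)\notin\Delta$ for some essential triangulation.
\end{itemize}
The second condition is the one relevant for ideal points.

\begin{theorem}\label{Thm:honest}
Suppose that every point of $\Sigma$ is smooth or transversal, and that the zeros of $dx$ are simple. Then \eqref{main} holds on the undeformed geometric component, for any essential triangulation.
\end{theorem}

The proofs occupy Sec.~\ref{Sec.proof}. In Sec.~\ref{Sec.xy} we characterise $\Psi$ by its poles and by its $x$-$y$ transform. We check the same properties for $\Phi$ in Sec.~\ref{Sec.poles}, and deduce the two theorems in Sec.~\ref{Sec.gen} and Sec.~\ref{Sec.honest}. The examples in Sec.~\ref{Sec.Ex} include the formula of Borot and Eynard for $L^2R$ to all orders. Sec.~\ref{Sec.Nahm} applies the result to Nahm sums. One lemma on TR is proved in Appendix \ref{App}.

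\section{Identification of the two wave functions}\label{Sec.proof}

Integrals such as \eqref{SI} are always formal Gaussian expansions at a non-degenerate critical point. They obey Fubini's theorem, integration by parts, change of variables and differentiation in parameters. Indeed, at each order in $\hbar$ these rules are rational identities in finitely many Taylor coefficients, and they hold for convergent Laplace integrals.

\subsection{The $x$-$y$ transformation of wave functions}\label{Sec.xy}
On wave functions the $x$-$y$ transformation acts as a formal Laplace transform \cite{We,HS1}. We need it only near one point.

Let $a$ be a zero of $dx$ at which $y$ is a local coordinate. Let $\mathcal M_a$ be the field of meromorphic germs at $a$, and let $dS^\vee=x\,dy$ and $S=xy-S^\vee$. For $\varrho\in\mathcal M_a[[\hbar]]$ and $p\ne a$, expansion at $\eta=y(p)$ gives
\begin{equation}\label{Fourier}
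\int\frac{d\eta}{\sqrt{2\pi\hbar}}\,e^{(x(p)\eta-S^\vee(\eta))/\hbar}\varrho(\eta)=e^{S/\hbar}\sqrt{\frac{dy}{dx}}\,\Big(\varrho+\sum_{k\ge1}\hbar^kD_k\varrho\Big).
\end{equation}
The $D_k$ are differential operators with coefficients in $\mathcal M_a$. Hence every
\[
\chi\in e^{S/\hbar}\sqrt{dy/dx}\;\mathcal M_a[[\hbar]]
\]
is of the form \eqref{Fourier} for a unique $\varrho=:\chi^\vee$. If $h$ is holomorphic at $x(a)$, then
\begin{equation}\label{rules}
\begin{aligned}
(\hbar\partial_x\chi)^\vee&=y\,\chi^\vee,\\
(h(x)\chi)^\vee&=h\big(x(y)-\hbar\partial_y\big)\chi^\vee=\Big(h-\hbar h'\partial_y-\tfrac\hbar2h''x'(y)+O(\hbar^2)\Big)\chi^\vee .
\end{aligned}
\end{equation}
Each power of $\hbar$ in the last expansion multiplies a differential operator with holomorphic coefficients.

\begin{definition}
We call $\chi$ \emph{regular at $a$} if all coefficients of $\chi^\vee$ are holomorphic at $a$. Let $\Omega$ be holomorphic and non-zero at $a$. A series $F\in\mathcal M_a[[\hbar]]$ is \emph{$\Omega$-regular at $a$} if $e^{S/\hbar}\sqrt{\Omega/dx}\,F$ is regular at $a$.
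\end{definition}

By \eqref{rules}, this notion does not change if $\Omega$ is multiplied by a non-vanishing holomorphic function of $x$. By \eqref{Fourier}, the first non-zero coefficient of an $\Omega$-regular series is holomorphic at $a$.

Now let $\Sigma$ be a spectral curve and fix $o\notin R$. A \emph{source} $\Lambda$ is a finite linear combination of integrals along paths in $\Sigma\setminus R$ and of evaluations $\mathrm{ev}_w:\omega\mapsto(\omega/dx)(w)$ with $w\notin R$. Applied to one variable of $B$, it gives a one-form $\Lambda B$ which is holomorphic near $R$. For $p$ near $a\in R$ put
\begin{equation}\label{psiL}
\psi_\Lambda(p)=\frac{e^{S(p)/\hbar}}{E(p,o)\sqrt{dx(p)}}\exp\bigg(\int_a^p\Lambda B+\sum_{\rm stable}\frac{\hbar^{2g-2+n}}{n!}\Big(\int_o^p+\Lambda\Big)^{\otimes n}\omega_{g,n}\bigg).
\end{equation}

\begin{lemma}\label{lem:tech}
For every source $\Lambda$, the series $\psi_\Lambda$ is regular at $a$.
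\end{lemma}
\noindent The proof is given in Appendix \ref{App}.

\begin{lemma}\label{lem:Psi}
The coefficients of $\Psi$ are meromorphic functions on $\Sigma$ whose poles outside $R$ are bounded by $G$. The series $\Psi$ is $\Omega$-regular at every $a\in R$.
\end{lemma}
\begin{proof}
Moving $p$ around $\mathcal A_k$ multiplies every term of $\mathcal T_\kappa(p+D)$ by $e^{2\pi i\kappa'_k}$. Moving $p$ around $\mathcal B_k$ replaces $u$ by $u+e_k$ in the stable terms and adds $\Pi e_k$ to $\ab$. After shifting the summation index, we see that $\mathcal T_\kappa$ has the same factors of automorphy as $\theta[\kappa]$. The stable forms have no residues and no poles outside $R$. This proves the first statement.

Write $D=\sum_jk_jP_j$, so that $\sum_jk_j=-1$. The expression
\[
\theta[\kappa](\ab(p+D))^2\prod_jE(p,P_j)^{2k_j}
\]
is a one-form in $p$ with divisor $2G+2D=\dv\Omega$. Up to sign, the factors of automorphy of $\theta[\kappa]$ and of $E(p,P_j)$ along $\mathcal B_k$ are $e^{-\pi i\Pi_{kk}-2\pi i\ab_k(p+D)}$ and $e^{-\pi i\Pi_{kk}-2\pi i\ab_k(p-P_j)}$. They cancel in the product, so its monodromy is $\pm1$. It is therefore a constant multiple of $\Omega$. Up to a constant we obtain
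\[
e^{S/\hbar}\sqrt{\Omega/dx}\;\Psi=\frac{e^{S/\hbar}}{\sqrt{dx}}\prod_jE(p,P_j)^{k_j}\;\mathcal T_\kappa(p+D).
\]
The source $\Lambda_u=\int_{o+D}+\oint_{u\cdot\mathcal B}$ satisfies
\[
\Lambda_uB=d\log\Big(E(p,o)\prod_jE(p,P_j)^{k_j}\Big)+2\pi i\,u^Td\ab .
\]
So the term with index $u$ is a constant multiple of $\psi_{\Lambda_u}$, which is regular by Lemma \ref{lem:tech}. At each order in $\hbar$ the sum over $u$ converges uniformly on an annulus around $a$. Hence the sum is regular too.
\end{proof}

\begin{proposition}\label{prop:char}
Let $F=1+O(\hbar)$ be a series of meromorphic functions on $\Sigma$ without poles outside $R$. Suppose that $F$ is $\Omega$-regular at each $a\in R$, possibly after replacing $y$ by $y+c_ax$. Then $\Psi=c(\hbar)F$ with $c(\hbar)\in1+\hbar\,\C[[\hbar]]$.
\end{proposition}
\begin{proof}
The stable forms do not depend on $c_a$, so Lemma \ref{lem:Psi} holds for each of these choices of $y$. Suppose that $\Psi-cF=\hbar^nh+O(\hbar^{n+1})$ for some $c\in\C[\hbar]$. The left-hand side is $\Omega$-regular at each $a$, so $h$ has no pole in $R$. Its other poles are bounded by $G$, and $h^0(G)=1$. Thus $h$ is constant and can be absorbed into $c$. Induction on $n$ finishes the proof.
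\end{proof}

\subsection{The poles of $\Phi$}\label{Sec.poles}
We compactify $\cZ$ to $\overline\cZ=(\PP^1)^N$ and use forms and vector fields that are logarithmic along $\overline\cZ\setminus\cZ$. The logarithmic cotangent bundle is generated by
\[
dZ_i''=\frac{dz_i}{z_i(z_i-1)}\qquad\text{and}\qquad dZ_i=(z_i-1)\,dZ_i''.
\]
Hence $\Delta$ is exactly the set where $dX_1,\dots,dX_N$, or equivalently $dU_1,\dots,dU_N$, fail to be a frame of this bundle.

Individual Feynman diagrams of \eqref{SI} have poles along $z_i=1$. The next statement shows that these cancel.

\begin{proposition}\label{prop:log}
For arbitrary complex $b$ and symmetric $Q$, every $\Phi_n$ is holomorphic on $\overline\cZ\setminus\Delta$.
\end{proposition}
\begin{proof}
Multiplying the integrand of \eqref{SI} by $e^{-v^T\tilde Z}$ shifts $U$ by $\hbar v$. We insert $(1-e^{-\tilde Z_i})\varphi(\tilde Z_i)=\varphi(\tilde Z_i+\hbar)$ and shift $\tilde Z_i$ back. This gives
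\begin{equation}\label{diff}
\psi(U)-\psi(U+\hbar e_i)=e^{U_i+\hbar(b_i+Q_{ii}/2)}\,\psi(U+\hbar Qe_i),\qquad i=1,\dots,N.
\end{equation}
We work near a point of $\overline\cZ\setminus\Delta$. There the derivative $\partial_v=\sum_jv_j\partial_{U_j}$ is a holomorphic logarithmic vector field for each $v\in\C^N$. The forms $dZ_j$ are logarithmic, and so is $d\log\alpha$ by \eqref{alpha}. Therefore the $U$-derivatives of $S$ of order at least two are holomorphic, as are those of $\log\alpha$ of order at least one. It follows that
\[
(e^{S/\hbar}\alpha)^{-1}\circ e^{\hbar\partial_v}\circ(e^{S/\hbar}\alpha)=e^{-v^TZ}\,T_v,\qquad T_v=1+\hbar(\partial_v+h_v)+O(\hbar^2),
\]
where $h_v$ is a holomorphic function and all coefficients of $T_v$ are holomorphic differential operators. Since $z_i^{-1}+z_i''=1$, equation \eqref{diff} becomes
\[
(T_{e_i}-1)\Phi+(z_i-1)(T_{Qe_i}-1)\Phi=0.
\]
The chain rule gives $\partial_{e_i}+(z_i-1)\partial_{Qe_i}=z_i(z_i-1)\partial_{z_i}$. We divide the equation by $\hbar$, and also by $z_i$ if $z_i=\infty$ at our point. The result is
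\begin{equation}\label{transport}
\Big(V_i+\sum_{k\ge1}\hbar^kD_{i,k}\Big)\Phi=0,\qquad i=1,\dots,N.
\end{equation}
Here $V_1,\dots,V_N$ is a frame of logarithmic vector fields and the $D_{i,k}$ are holomorphic differential operators. No function is added to $V_i$ at order $\hbar^0$, because $\Phi=1+O(\hbar)$ is a solution.

Suppose that $\Phi_1,\dots,\Phi_{n-1}$ are holomorphic. Then \eqref{transport} says that $d\Phi_n$ is a logarithmic form. But $\Phi_n$ is rational, and a pole of $\Phi_n$ along a divisor would give $d\Phi_n$ a pole of order at least two. So $\Phi_n$ is holomorphic.
\end{proof}

\begin{lemma}\label{lem:span}
If $dX_1,\dots,dX_{N-1}$ are independent in the logarithmic cotangent space at a point of $\overline\cZ$, then together with $dx$ and $dy$ they span it.
\end{lemma}
\begin{proof}
The symmetry of $Q$ gives $\sum_jdX_j\wedge dY_j=0$. Let $v$ be a logarithmic tangent vector killed by all $dX_j$ and by $dY_N$. Contracting with $v$ gives $\sum_{j<N}dY_j(v)\,dX_j=0$, so all $dY_j(v)$ vanish. Then $v$ is killed by all $dZ_i$ and $dZ_i''$, and $v=0$.
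\end{proof}

\begin{proposition}\label{prop:points}
Let $\Sigma$ be the projective model of a component of $C_t$ on which $\delta\not\equiv0$, and let $P\in\Sigma$.
\begin{enumerate}
\item[(i)] If $z(P)\notin\Delta$, then $P$ is not a zero of $dx$, and $\Phi$ has no pole at $P$.
\item[(ii)] Suppose that $z(P)\in\cZ\cap\Delta$ and that $dX_1,\dots,dX_{N-1}$ are independent at $z(P)$. Then $dx$ vanishes at $P$, the forms $dy$ and $\Omega$ are holomorphic and non-zero at $P$, and $\Phi$ is $\Omega$-regular at $P$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) If $z(P)\in\cZ$, then $x$ is a local coordinate at $P$. Otherwise some $dZ_i$ or $dZ_i''$ has a pole at $P$. On $\Sigma$ this form is a holomorphic multiple of $dx$, so $dx$ has a pole too. The statement on $\Phi$ is Proposition \ref{prop:log}.

(ii) The curve $C_t$ is smooth at $P$, and $dx$ vanishes on its tangent line. By Lemma \ref{lem:span}, the functions $X_1,\dots,X_{N-1},y$ are local coordinates on $\cZ$, so $dy\neq0$ at $P$. The form $dX_1\wedge\dots\wedge dX_N/\tau$ is holomorphic and nowhere zero on $\cZ$, and $\Omega$ is its Poincar\'e residue along $C_t$. Hence $\Omega$ is holomorphic and non-zero at $P$.

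In \eqref{SI} we use the integration variables $\tilde Y=-\bB^{-T}\tilde Z$. Then $X$ enters only through the factor $e^{X^T\tilde Y/\hbar}$. We first integrate over $\tilde Y_1,\dots,\tilde Y_{N-1}$ at fixed $\tilde Y_N=\eta$. The critical point is the point of $C_t$ with $y=\eta$, and the Hessian is $-(\partial X_j/\partial Y_k)_{j,k<N}$. This matrix is invertible at $P$, because $X_1,\dots,X_{N-1},y$ are coordinates. So the inner integral equals $e^{(x\eta-S^\vee(\eta))/\hbar}\varrho(\eta)$, where $\varrho$ has holomorphic coefficients at $P$. The remaining integral is \eqref{Fourier}, so $\psi$ is regular at $P$. Finally, \eqref{alpha} shows that on $\Sigma$ we have $\alpha=\text{const}\cdot e^{cx}\sqrt{\Omega/dx}$.
\end{proof}

\subsection{Generic gluing curves}\label{Sec.gen}

\begin{proof}[Proof of Theorem \ref{Thm:main}(a)]
Locally on $\overline\cZ$, each $e^{X_j}$ with $j<N$ is a unit times a Laurent monomial in the equations of the boundary. By principalisation of monomial ideals \cite{Go}, finitely many blow-ups of intersections of boundary components give a variety $\widetilde\cZ\to\overline\cZ$ on which these functions define a morphism $\mathbf e:\widetilde\cZ\to(\PP^1)^{N-1}$. Under such blow-ups the logarithmic cotangent bundle pulls back to the logarithmic cotangent bundle.

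By generic smoothness there is a dense Zariski open set $\mathcal U\subset(\C^*)^{N-1}$ whose points are regular values of the restriction of $\mathbf e$ to every stratum of $\widetilde\cZ$, including the open one. The logarithmic tangent space at a point maps onto the tangent space of its stratum. So for $t\in\mathcal U$ the forms $dX_1,\dots,dX_{N-1}$ are logarithmically independent along $\mathbf e^{-1}(t)$. Hence they are so along the closure of $C_t$ in $\overline\cZ$.

Let $C$ be a component of the smooth curve $C_t$, and let $K$ be the line bundle of one-forms on $\Sigma$ with logarithmic poles on $\Sigma\setminus C$. For $P\in\Sigma$, pull-back maps the logarithmic cotangent space at $z(P)$ onto $K_P$. This is clear for $P\in C$, and at a puncture it holds because some $dZ_i$ or $dZ_i''$ has a residue there. The kernel is therefore spanned by $dX_1,\dots,dX_{N-1}$. We draw two conclusions:
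\begin{itemize}
\item By Lemma \ref{lem:span}, the sections $dx$ and $dy$ of $K$ have no common zero.
\item In framing $\epsilon$, we have $z(P)\in\Delta$ if and only if the section $dx+\epsilon\,dy$ of $K$ vanishes at $P$.
\end{itemize}
The zero divisor of this section is the fibre of $-dx/dy:\Sigma\to\PP^1$ over $\epsilon$. For all but finitely many $\epsilon$ it is reduced and contained in $C$. Then Proposition \ref{prop:points}(ii) applies at its points, and Proposition \ref{prop:points}(i) applies at all other points of $\Sigma$. So $\Sigma$ is a spectral curve, and Proposition \ref{prop:char} with $F=\Phi$ gives \eqref{main}.
\end{proof}

For part (b) we use the following observation. A Zariski tangent vector to $C_\one$ is a solution of the gluing equations over the dual numbers. Developing it gives a first-order deformation of $(\rho,\xi)$. The shapes are recovered from this deformation as cross-ratios of points in the orbit of $\xi$. Thus
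\begin{equation}\label{tangent}
T_zC_\one\hookrightarrow\{\text{first-order deformations of }(\rho,\xi)\}/\text{conjugation}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm:main}(b)]
Take a tangent vector to $C_\one$ at the complete structure. The trace $\pm2\cosh(x/2)$ of the meridian is stationary along it. By infinitesimal rigidity \cite[Ch.~8]{Ka}, we may assume that $\rho$ does not move. Moving $\xi$ away from the fixed point of a parabolic element changes the multiplier $e^{\pm x}$ to first order. So by \eqref{tangent}, $dx$ is injective on the tangent space. This means that $\tau\ne0$ at the complete structure.

Join $p$ to $p'$ by a path in the geometric component on which $\tau\neq0$. The edge map is a submersion along this path. Hence $p_t$ and $p_t'$ lie on the same component of $C_t$ when $t$ is close to $\one$. Each $\Phi_n$ is continuous in $(z,\epsilon)$ where $\tau\neq0$, so the claim follows from part (a).
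\end{proof}

\subsection{The undeformed curve}\label{Sec.honest}
A given triangulation may degenerate at smooth points of $\Sigma$, so we need to change it. We use two theorems of Kalelkar, Schleimer and Segerman.
\begin{itemize}
\item If the cusps of the universal cover of $M$ are labelled equivariantly, and infinitely many labels occur, then there is an ideal triangulation in which the two ends of every lifted edge have different labels \cite{KSS1}.
\item Call an essential triangulation \emph{isolated} if no 2--3 move leads to an essential one. Any two essential triangulations that are not isolated are connected by 2--3 and 3--2 moves through essential triangulations \cite{KSS2}.
\end{itemize}

Our $M$ has no isolated triangulation. In an isolated one, any two distinct adjacent tetrahedra would have lifts with the same four vertices. All shapes would then be images of $z_1$ under the anharmonic group, and the geometric component would be a sphere with three punctures. However, $dx$ and $dy$ have rational residues, and they are not proportional because the cusp shape is not real. Since $\iota$ reverses their residues, there are at least four punctures.

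The 2--3 moves identify the curves $\Sigma$ of all essential triangulations. The operator argument in the next proof goes back to Dimofte \cite{Di}.

\begin{lemma}\label{lem:pachner}
For any two essential triangulations, the restrictions of $\psi$ to $\Sigma$ agree up to a factor $c(\hbar)\exp(h_2(x)/\hbar+h_1(x))$, where $h_k$ is a polynomial of degree at most $k$.
\end{lemma}
\begin{proof}
We work near the complete structure, where the $X_j$ are coordinates. Put
\[
\hat Z=-\hbar\partial_U,\qquad\hat Z''=U+\hbar b+\hbar Q\partial_U,\qquad \hat Z_i'=i\pi+\tfrac\hbar2-\hat Z_i-\hat Z_i''.
\]
These operators are linear combinations of $X_j$, $\hbar\partial_{X_j}$, $1$ and $\hbar$. They satisfy the following conditions.
\begin{itemize}
\item Operators of different tetrahedra commute, $[\hat Z_i'',\hat Z_i]=\hbar$, and the three operators of a tetrahedron sum to $i\pi+\hbar/2$.
\item The sum around the $j$-th edge is $X_j+2\pi i+\hbar$, and the signed sum along the meridian is $x$.
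\end{itemize}
Call any such system of operators a \emph{realisation}. In a realisation the operators $\hat Y=-\bB^{-T}\hat Z$ commute and satisfy $[\hat Y_j,X_k]=\hbar\delta_{jk}$. So any two realisations are conjugate by $\exp(h_2(X)/\hbar+h_1(X))$.

With $\hat z_i=e^{\hat Z_i}$ and so on, equation \eqref{diff} reads
\begin{equation}\label{ops}
(\hat z_i''+\hat z_i^{-1}-1)\psi=0,\qquad i=1,\dots,N.
\end{equation}
The leading order of \eqref{ops} determines $dS$ on the given branch, and by \eqref{transport} the solution is then unique up to a constant. So, up to the factors allowed in the lemma, $\psi$ is characterised by \eqref{ops} in any realisation. Since
\[
\hat z(\hat z''+\hat z^{-1}-1)=-(\hat z+\hat z'^{-1}-1),
\]
these equations are invariant under cyclic relabelling of a tetrahedron. A different omitted edge or a different path for the meridian only amounts to a linear change of $X$. It remains to treat a 2--3 move.

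Let $\hat W_1,\hat W_2,\hat W_3$ be the operators at the new edge, with sum $X_0+2\pi i+\hbar$. Choose logarithms such that $X_0=0$ on $\Sigma$. The triple
\[
(\hat Z,\hat Z',\hat Z'')=(\hat W_2'+\hat W_3'',\ \hat W_1'+\hat W_2'',\ \hat W_3'+\hat W_1'')
\]
and the triple obtained from it by exchanging the indices $2$ and $3$ commute with $X_0$. They therefore act on restrictions to $X_0=0$. These formulae are the usual linear relations between the angles in a 2--3 move \cite[Sec.~3]{DG}, with $i\pi+\hbar/2$ in place of $i\pi$. Together with the remaining tetrahedra they give a realisation for the old triangulation.

Let $\psi$ belong to the new triangulation. The three cyclic forms of \eqref{ops} give
\[
\hat w_1''\psi=(1-\hat w_1^{-1})\psi,\qquad \hat w_2'^{-1}\psi=(1-\hat w_2)\psi,\qquad \psi=(\hat w_3'+\hat w_3''^{-1})\psi .
\]
Using $\hat w_3'=-e^\hbar\hat w_3^{-1}\hat w_3''^{-1}$, we find
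\[
(\hat z''+\hat z^{-1}-1)\psi=-(\hat w_3'\hat w_1^{-1}+\hat w_2\hat w_3''^{-1})\psi=(e^{-X_0}-1)\,\hat w_2\hat w_3''^{-1}\psi .
\]
This vanishes at $X_0=0$, and the same holds for the second triple. So $\psi|_{X_0=0}$ solves \eqref{ops} for the old triangulation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:honest}]
By Lemma \ref{lem:pachner}, a change of triangulation multiplies $\Phi$ by a constant, multiplies $\Omega$ by $\text{const}\cdot e^{cx}$, and adds an affine function of $x$ to $y$. We may therefore check the assumptions of Proposition \ref{prop:char} at each $P\in\Sigma$ in a triangulation adapted to $P$.

If $P$ is transversal, we use Proposition \ref{prop:points}(i). If $P$ is smooth, we label the cusps by the orbit of $\xi$ at $P$. By \cite{KSS1} there is a triangulation, necessarily essential, with $z(P)\in\cZ$. By \eqref{tangent} the tangent space of $C_\one$ at $z(P)$ is a line, so $dX_1,\dots,dX_{N-1}$ are independent there. Hence one of the two parts of Proposition \ref{prop:points} applies.
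\end{proof}

\subsection{Examples}\label{Sec.Ex}
In this subsection $t=\one$, $\epsilon=0$ and $T=e^x+e^{-x}$.

\subsubsection{Verification at first order for the figure-eight knot}
The datum of \cite{DG} has $Q=\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$, and we may take $f=0$, $f''=(1,1)$. The curve is $z_1z_2(z_1-1)(z_2-1)=1$ with $e^x=z_2(1-z_1)$. Both $\delta$ and $\tau$ are proportional to
\[
s=z_1+z_2-1,\qquad s^2=T^2-2T-3.
\]
So $\Sigma$ is elliptic and $\Omega$ is holomorphic. The punctures $(0,\infty)$, $(\infty,0)$, $(1,\infty)$, $(\infty,1)$ are not in $\Delta$, and \eqref{main} holds with $D=-G$ and $\kappa$ odd. The known two-loop term \cite{DGLZ} is, in our normalisation,
\[
\Phi_1=\frac{T^3-T^2-5T+17}{24\,s^3}-\frac18 .
\]
It is finite at the punctures. At each zero of $s$ it has the polar part of $5/(72\zeta)$, where $\zeta=\frac12\int_{\sigma p}^py\,dx$. Inserting $\omega_{0,3}$ and $\omega_{1,1}$ into \eqref{tau} gives the same polar part for $[\hbar]\Psi$. The difference is an elliptic function with at most one simple pole, hence constant.

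\subsubsection{The bundle $L^2R$}
This is the second test case of \cite{DFM,BE}. Its monodromy triangulation \cite{Gu} has three tetrahedra. The edges of valence four and six, and the meridian modulo edges, give
\[
X_1=Z_1''+Z_2''+2Z_3''-2\pi i,\quad X_2=2Z_1+2Z_2+2Z_3'-2\pi i,\quad x=Z_1''+Z_3''-i\pi .
\]
Thus $Q=vv^T$ with $v=(1,1,-1)$, $f=0$, $f''=(1,1,0)$ and $\delta\propto z_1+z_2+z_3-2$. The geometric component is the elliptic curve
\[
(z_1'',z_2'',z_3'')=(-\lambda e^x,-\lambda e^{-x},1/\lambda),\qquad \lambda+2/\lambda=1-T.
\]
On it $\tau\propto s=\lambda-2/\lambda$ and $s^2=T^2-2T-7$. Proposition \ref{prop:points}(ii) applies at the four zeros of $s$. At the four poles of $dx$ the shapes are $(0,\infty,1)$, $(\infty,0,1)$, $(-1,1,0)$ and $(1,-1,0)$, and these points are not in $\Delta$.

The only other puncture is $\lambda=1$, $e^x=-1$, where all $z_i$ are infinite. We treat it directly. Nearby we can choose logarithms such that $U=(\tilde x,-\tilde x,0)$ with $\tilde x$ small. In \eqref{SI} we substitute
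\[
(e^{-\tilde Z_1},e^{-\tilde Z_2},e^{-\tilde Z_3})=(re^{-\eta},\,re^{\eta},\,r^2e^{\zeta}).
\]
Then $e^{-b^T\tilde Z}d^3\tilde Z\propto dr\,d\eta\,d\zeta$. The integrand is holomorphic at $r=0$, with phase
\[
\tfrac12\zeta^2-2\eta\tilde x+2r\cosh\eta+O(r^2).
\]
At $\tilde x=0$ our critical point is $r=\zeta=\cosh\eta=0$, and it is non-degenerate. So $\Phi$ has no pole there, and Proposition \ref{prop:char} applies.

We now recover the form \eqref{BE}. Let $\mathcal P$ be the sum of the four poles of $dx$, and let $p_2$ be a generic point. The series $\Phi$ is also $\Omega'$-regular for $\Omega'=\sinh^2\big(\frac{x-x(p_2)}2\big)\Omega$. With $G=\sigma p_2$ we have $\frac12\dv\Omega'-G=p_2-\frac12\mathcal P$, and $\kappa$ does not depend on $p_2$. Proposition \ref{prop:char} and the symmetry in $p_1,p_2$ give
\[
\Psi_\kappa(p_1+p_2-\tfrac12\mathcal P)=c(\hbar)\,\Phi(p_1)\Phi(p_2).
\]
The involution $\iota$ exchanges $z_1$ and $z_2$, so it preserves $\Phi$. Hence, to all orders,
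\[
\Psi_\kappa(p+\iota p-\tfrac12\mathcal P)=c(\hbar)\,\Phi(p)^2 .
\]
The stable forms are odd under $\sigma:s\mapsto-s$, and the base divisor $\frac12\mathcal P$ selects their odd primitives. This is \eqref{BE} with $o$ at a ramification point, as in \cite{BE}, and with the integrals understood as finite parts.

\subsubsection{A manifold for which the limit is needed}\label{ex:cover}
Lift the triangulation of the figure-eight complement to its double cover. With indices modulo $4$, the edge sums are
\[
2Z_k+2Z_{k+1}+Z''_{k+2}+Z''_{k+3}\quad(k\text{ even}),\qquad 2Z'_k+2Z'_{k+1}+Z''_{k+2}+Z''_{k+3}\quad(k\text{ odd}).
\]
On vectors that are even or odd under the deck transformation, $Q$ acts by
\[
Q_+=\begin{pmatrix}1&1\\1&1\end{pmatrix}\qquad\text{or}\qquad Q_-=-\frac23\begin{pmatrix}1&2\\2&1\end{pmatrix}.
\]
The geometric component $z_{k+2}=z_k$ is the curve of the figure-eight knot. Put $r_k=1/(z_k-1)$. The odd block $Q_-+\diag(r_0,r_1)$ of the Hessian has determinant $r_0r_1(2T+3)/3$.

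Consider a point with $T=-\frac32$ and $s=\frac32$. There $dx\neq0$, and $r_0,r_1$ are the roots of $r^2-r+2$. The odd block has a kernel vector $n$ with $n_0^2=3r_1-2$ and $n_1^2=3r_0-2$. By parity, a two-loop diagram contains at most two odd propagators. The three diagrams that contain two give $\Phi_1$ a double pole, whose coefficient is a non-zero multiple of
\[
\sum_{k=0,1}\Li_{-2}(z_k^{-1})\,n_k^4-3\,c^T\big(Q_++\diag(r_0,r_1)\big)^{-1}c=258-240\ne0 .
\]
Here $c_k=\Li_{-1}(z_k^{-1})n_k^2=10+2r_k$. By Lemma \ref{lem:Psi}, $\Psi$ has at most a simple pole at this point. So \eqref{main} fails on the undeformed curve, while Theorem \ref{Thm:main}(b) still applies.

\section{Application to Nahm Sums}\label{Sec.Nahm}

Let $q=e^\hbar$. The generating series of a symmetric quiver is an instance of the Nahm sum
\[
\mathcal N(\mathsf x)=\sum_{d\in\Z_{\ge0}^N}\frac{q^{\frac12d^TQd+b^Td}}{(q;q)_{d_1}\cdots(q;q)_{d_N}}\,\mathsf x_1^{d_1}\cdots\mathsf x_N^{d_N}\in\C((\hbar))[[\mathsf x]].
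\]
Larraguivel, Noshchenko, Panfil and Su\l kowski \cite{LNPS} conjectured that its restrictions to one variable are computed by TR, and they tested this on a number of curves of genus zero. We prove it for generic parameters, in any rank and genus.

The corner $z=\one$ of $\overline\cZ$ is not in $\Delta$, because $\delta(\one)=\det\bB$. If $Z_i$ is the principal logarithm, then the $\mathsf x_i=e^{U_i}$ are holomorphic coordinates at this corner.

\begin{lemma}\label{lem:corner}
The functions $S$, $\alpha$ and $\Phi_n$ are holomorphic at $z=\one$. Moreover $\mathcal N=\psi/\psi|_{z=\one}$ and $\Phi(\one)=e^{-N\hbar/24}$.
\end{lemma}
\begin{proof}
We have $S=N\pi^2/6-\frac12Z^TQZ-\sum_i\Li_2(z_i'')$. By \eqref{alpha}, $\alpha$ is holomorphic with $\alpha(\one)^{-2}=(-1)^N$. For $\Phi_n$ we use Proposition \ref{prop:log}. So $\psi/\psi|_{z=\one}$ lies in $\C((\hbar))[[\mathsf x]]$. The equations \eqref{diff} determine such a series from its constant term, and $\mathcal N$ solves them.

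At fixed $U$, the integral \eqref{SI} satisfies $\partial_b\psi=\hbar\partial_U\psi$, and its derivative in a direction $\dot Q$ is $\frac\hbar2\partial_U^T\dot Q\,\partial_U\psi$. Neither expression has a constant term in $\mathsf x$. Thus $\Phi(\one)$ does not depend on $Q$ and $b$. We take $Q=\mathrm{Id}$ and $b_i=-\frac12$, which reduces the claim to $N=1$. Then $\mathcal N=(-\mathsf x;q)_\infty$ with $\mathsf x=z-1$, and
\[
\log\frac{\Phi(z)}{\Phi(1)}=\sum_{n\ge2}\frac{\beta_n\hbar^{n-1}}{n!}\Li_{2-n}(1-z)\longrightarrow-\frac\hbar{12}\qquad(z\to\infty).
\]
At $z=\infty$ the integral is Gaussian and gives $\Phi(\infty)=e^{-\hbar/8}$. Hence $\Phi(1)=e^{-\hbar/24}$.
\end{proof}

Let $Q$ be rational with common denominator $k$, and let $b=\frac12(Qf+f'')$ with $f,f''$ integral. The \emph{quiver datum} is given, up to additive constants, by $X_j=k(U_j-U_N)$ for $j<N$ and $x=U_N$. It has $y=-\sum_iZ_i$, and framing replaces $Q$ by $Q-\epsilon\one\one^T$. For $c\in(\C^*)^N$ with $c_N=1$, the line $\mathsf x=c\,e^x$ is a branch of a gluing curve through the corner. Let $\Sigma$ be the corresponding component, which is the curve of the quiver A-polynomial, and let $P_0\in\Sigma$ be the point $e^x=0$ of this branch.

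\begin{corollary}\label{cor:Nahm}
For generic $c$ and all but finitely many framings,
\[
\mathcal N(c\,e^{x(p)})=\exp\Big(\frac1\hbar\int_{P_0}^py\,dx\Big)\,\frac{\alpha(p)\,\Psi(p)}{\alpha(P_0)\,\Psi(P_0)} .
\]
\end{corollary}
\begin{proof}
Combine Theorem \ref{Thm:main}(a) with Lemma \ref{lem:corner}.
\end{proof}

The series $\Phi$ depends only on $Q$ and $b$. So the quiver curves of a triangulation fix the constant that Theorem \ref{Thm:main} leaves open.

\begin{corollary}\label{cor:const}
Let $Q,b$ come from an essential triangulation of $M$, and let $z^\circ$ be the complete structure. Then
\[
\Phi(z^\circ)=e^{-N\hbar/24}\lim\frac{\Psi(p)}{\Psi(P_0)} .
\]
Here $p$ runs over points of the curves in Corollary \ref{cor:Nahm}, with $z(p)\to z^\circ$ and $\epsilon\to0$.
\end{corollary}
\begin{proof}
On these curves $\Phi(p)=e^{-N\hbar/24}\Psi(p)/\Psi(P_0)$. Their union is a constructible subset of $\cZ$. It has interior points near the corner, so it is dense. The claim follows because $\tau(z^\circ)\ne0$.
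\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:tech}}\label{App}

We first derive a second-order equation for the family $\psi_\Lambda$. It is a local form of the equations used for quantum curves in \cite{Iw,EGMO}. We then exchange $x$ and $y$ in this equation and compare pole orders.

The input is the linear and quadratic loop equations \cite{BEO}. For fixed points $I$ outside $R$, they state that
\[
\frac{\omega_{g,n+1}(w,I)+\omega_{g,n+1}(\sigma w,I)}{dx(w)}
\]
and
\[
\frac{\omega_{g-1,n+2}(w,\sigma w,I)+\sum\omega_{g_1,|I_1|+1}(w,I_1)\,\omega_{g_2,|I_2|+1}(\sigma w,I_2)}{dx(w)^2}
\]
are holomorphic at $w=a$. The sum now includes $\omega_{0,1}$.

\emph{Step 1.} Fix $\Lambda$ and write $\psi=\psi_\Lambda$. Choose a small disc $|x(w)-x(a)|\le r$ around $a$ which misses $o$ and the support of $\Lambda$. Let $p\neq a$ be an interior point, and put $x=x(p)$ and $\Gamma=\int_o^p+\Lambda$. For $k=1,2$ define
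\[
\cW_k(w_1,\dots,w_k)=\sum_{g,n\ge0}\frac{\hbar^{2g-2+k+n}}{n!}\,\frac{\Gamma^{\otimes n}\omega_{g,k+n}(w_1,\dots,w_k,\cdot)}{dx(w_1)\cdots dx(w_k)} .
\]
By the loop equations,
\[
\ell_1=\cW_1(w)+\cW_1(\sigma w),\qquad \ell_2=\cW_1(w)\cW_1(\sigma w)+\cW_2(w,\sigma w)
\]
are functions of $x(w)$ without a pole at $x(a)$. Their only pole in the disc is a simple one at $x(w)=x$. It comes from
\[
\int_o^pB(w,\cdot)=d_w\log\frac{E(w,p)}{E(w,o)} .
\]
In the coordinate $x$, the prime form $E(w,p)$ equals $\pm(x(w)-x)$ up to terms of third order. Comparing with \eqref{psiL}, we find for $w\to p$
\[
\cW_1(w)=\frac1{x(w)-x}+\partial_x\log\psi+O(x(w)-x).
\]
At fixed $w$ we also have $\partial_x\cW_1(w)=\cW_2(w,p)$.

Put $\gamma=\cW_1(\sigma p)$. By the last two formulae, the constant Laurent coefficients of $\ell_1$ and $\ell_2$ at $x(w)=x$ are
\[
\partial_x\log\psi+\gamma\qquad\text{and}\qquad\gamma\,\partial_x\log\psi+\partial_x\gamma,
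\]
where $\partial_x\gamma$ is the total derivative. These coefficients are extracted by
\[
\langle\ell\rangle=\frac1{2\pi i}\oint_{|x(w)-x(a)|=r}\frac{\ell\;dx(w)}{x(w)-x}.
\]
Thus $\partial_x\psi+\gamma\psi=\langle\ell_1\psi\rangle$ and $\partial_x(\gamma\psi)=\langle\ell_2\psi\rangle$. Eliminating $\gamma$ gives
\begin{equation}\label{A1}
\partial_x^2\psi-\partial_x\langle\ell_1\psi\rangle+\langle\ell_2\psi\rangle=0 .
\end{equation}

\emph{Step 2.} For $w$ on the boundary of the disc, let $\nabla_w$ be the derivative with respect to $\Lambda$ in the direction $\mathrm{ev}_w$. Differentiating \eqref{psiL} gives
\[
\nabla_w\log\psi=\cW_1(w)-\frac{y(w)}\hbar-c_1(w),\qquad \nabla_w\nabla_{\sigma w}\log\psi=\cW_2(w,\sigma w)-c_2(w).
\]
The functions $c_1,c_2$ come from $B$ and do not depend on $p$ or $\hbar$. Let $s_1=y+y\circ\sigma$ and $s_2=y\cdot(y\circ\sigma)$, which are holomorphic functions of $x$. Then
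\[
\hbar\,\ell_1\psi=s_1(x(w))\,\psi+\hbar\,\psi_1,\qquad \hbar^2\ell_2\psi=s_2(x(w))\,\psi+\hbar\,\psi_2 .
\]
Here $\psi_1$ and $\psi_2$ are linear combinations of $\psi$, $\nabla_w\psi$, $\nabla_{\sigma w}\psi$ and $\nabla_w\nabla_{\sigma w}\psi$. Their coefficients are polynomial in $\hbar$, analytic in $w$ and independent of $p$. Equation \eqref{A1} becomes
\begin{equation}\label{A2}
\frac1\hbar\Big((\hbar\partial_x)^2\psi-\hbar\partial_x(s_1\psi)+s_2\psi\Big)=\hbar\partial_x\langle\psi_1\rangle-\langle\psi_2\rangle .
\end{equation}
On the curve we have $y^2-s_1y+s_2=0$. By \eqref{rules}, the transform of the left-hand side of \eqref{A2} is therefore
\begin{equation}\label{A3}
\big((ys_1'-s_2')\,\partial_y+h+O(\hbar)\big)\psi^\vee,
\end{equation}
where $h$ is holomorphic and the higher terms are holomorphic differential operators. The leading coefficient is
\[
ys_1'-s_2'=(y-y\circ\sigma)\,\frac{dy}{dx}.
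\]
It does not vanish at $a$, since $dx$ has a simple zero there and $dy(a)\ne0$.

\emph{Step 3.} Say that a series $\chi$ has \emph{type $(n,d)$} if $[\hbar^k]\chi^\vee$ is holomorphic at $a$ for $k<n$, and $[\hbar^n]\chi^\vee$ has a pole of order at most $d$. This condition is the vanishing of certain Laurent coefficients. It is therefore preserved by derivatives and integrals in parameters. By \eqref{rules}, it is also preserved by $\hbar\partial_x$ and by multiplication with holomorphic functions of $x$, such as $1/(x(w)-x)$.

Suppose that the lemma is false. Let $n$ be minimal such that $[\hbar^n]\psi_\Lambda^\vee$ has a pole at $a$ for some source $\Lambda$. The order of this pole is bounded independently of $\Lambda$, because only finitely many $\omega_{g,k}$ contribute and each has a pole of finite order along $\{p_i=a\}$. Let $d\ge1$ be the maximal order, and choose $\Lambda$ which attains it.

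The wave functions of all sources have type $(n,d)$. Hence so do $\psi_1$ and $\psi_2$, and so does the right-hand side of \eqref{A2}. But the coefficient of $\hbar^n$ in \eqref{A3} has a pole of order exactly $d+1$. This contradiction proves the lemma.\qed

\begin{thebibliography}{ABDKS}

\bibitem[ABDKS]{ABDKS} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian and S.~Shadrin, \emph{A universal formula for the $x$-$y$ swap in topological recursion}, arXiv:2212.00320.

\bibitem[BE]{BE} G.~Borot and B.~Eynard, \emph{All-order asymptotics of hyperbolic knot invariants from non-perturbative topological recursion of A-polynomials}, arXiv:1205.2261.

\bibitem[BEO]{BEO} G.~Borot, B.~Eynard and N.~Orantin, \emph{Abstract loop equations, topological recursion, and applications}, arXiv:1303.5808.

\bibitem[DFM]{DFM} R.~Dijkgraaf, H.~Fuji and M.~Manabe, \emph{The volume conjecture, perturbative knot invariants, and recursion relations for topological strings}, arXiv:1010.4542.

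\bibitem[Di]{Di} T.~Dimofte, \emph{Quantum Riemann surfaces in Chern--Simons theory}, arXiv:1102.4847.

\bibitem[DG]{DG} T.~Dimofte and S.~Garoufalidis, \emph{The quantum content of the gluing equations}, arXiv:1202.6268.

\bibitem[DGLZ]{DGLZ} T.~Dimofte, S.~Gukov, J.~Lenells and D.~Zagier, \emph{Exact results for perturbative Chern--Simons theory with complex gauge group}, arXiv:0903.2472.

\bibitem[Du]{Du} N.~Dunfield, \emph{Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds}, Invent. Math. 136 (1999).

\bibitem[Ey]{Ey} B.~Eynard, \emph{A short overview of the ``Topological recursion''}, arXiv:1412.3286.

\bibitem[EGMO]{EGMO} B.~Eynard, E.~Garcia-Failde, O.~Marchal and N.~Orantin, \emph{Quantization of classical spectral curves via topological recursion}, arXiv:2106.04339.

\bibitem[EM]{EM} B.~Eynard and M.~Mari\~no, \emph{A holomorphic and background independent partition function for matrix models and topological strings}, arXiv:0810.4273.

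\bibitem[EO]{EO} B.~Eynard and N.~Orantin, \emph{Invariants of algebraic curves and topological expansion}, arXiv:math-ph/0702045.

\bibitem[Fay]{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[GSW]{GSW} S.~Garoufalidis, M.~Storzer and C.~Wheeler, \emph{Perturbative invariants of cusped hyperbolic 3-manifolds}, arXiv:2305.14884.

\bibitem[GZ]{GZ} S.~Garoufalidis and C.~Zickert, \emph{The symplectic properties of the $PGL(n,\C)$-gluing equations}, arXiv:1310.2497.

\bibitem[Go]{Go} R.~Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[Gu]{Gu} F.~Gu\'eritaud, \emph{On canonical triangulations of once-punctured torus bundles and two-bridge link complements}, with an appendix by D.~Futer, Geom. Topol. 10 (2006).

\bibitem[Ho]{Ho} A.~Hock, \emph{A simple formula for the $x$-$y$ symplectic transformation in topological recursion}, arXiv:2211.08917.

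\bibitem[HS1]{HS1} A.~Hock and S.~Shadrin, \emph{Quantum curves in the context of symplectic duality}, arXiv:2504.14924.

\bibitem[HS2]{HS2} A.~Hock and S.~Shadrin, \emph{Colored Jones polynomial of figure eight knot and non-perturbative topological recursion}, arXiv:2611.34110.

\bibitem[Iw]{Iw} K.~Iwaki, \emph{2-parameter $\tau$-function for the first Painlev\'e equation: topological recursion and direct monodromy problem via exact WKB analysis}, arXiv:1902.06439.

\bibitem[KSS1]{KSS1} T.~Kalelkar, S.~Schleimer and H.~Segerman, \emph{Connecting essential triangulations I: via 2-3 and 0-2 moves}, arXiv:2405.03539.

\bibitem[KSS2]{KSS2} T.~Kalelkar, S.~Schleimer and H.~Segerman, \emph{Connecting essential triangulations II: via 2-3 moves only}, arXiv:2407.16509.

\bibitem[Ka]{Ka} M.~Kapovich, \emph{Hyperbolic manifolds and discrete groups}, Progress in Math. 183, Birkh\"auser, 2001.

\bibitem[LNPS]{LNPS} H.~Larraguivel, D.~Noshchenko, M.~Panfil and P.~Su\l kowski, \emph{Nahm sums, quiver A-polynomials and topological recursion}, arXiv:2005.01776.

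\bibitem[NZ]{NZ} W.~Neumann and D.~Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology 24 (1985).

\bibitem[We]{We} Q.~Weller, \emph{The Laplace transform and quantum curves}, arXiv:2406.17081.

\end{thebibliography}

\end{document}
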